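# The linearity conjecture for multiple blocking sets in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let q be any power of a prime p > 100t². We prove that every minimal t-fold blocking set of PG(2,q) with fewer than tq + (q+3)/2 points is a disjoint union of t linear blocking sets. For p > Ct⁴ we prove the analogous statement in every dimension and codimension.

## 1. Introduction

Let q = p^h. A *t-fold s-blocking set* of PG(m,q) meets every subspace of codimension s in at least t points. For a subfield F_Q ⊆ F_q and an F_Q-subspace U ⊆ F_q^{m+1}, let 𝓑(U) be the set of points spanned by the nonzero vectors of U. If |U| = Qq^s, we call 𝓑(U) a *linear s-blocking set*. It has at most (Qq^s−1)/(Q−1) points and meets every subspace of codimension s in 1 mod Q points. In the plane we omit s = 1.

Sziklai [12] conjectured that small minimal blocking sets are linear, and that small minimal t-fold blocking sets are unions of linear ones when t is small enough.

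**Previous work.** The case t = 1 was classically known for h ≤ 3 and for Rédei-type sets, apart from some cases in small characteristic; see [14]. It is also the subject of Sziklai's recent preprint [13], whose text was not available to me. I claim no priority for t = 1 and do not use [13]. Van de Voorde [14] reduced the case t = 1 in higher dimensions to the plane, for general s under a hypothesis that depends on h.

For t ≥ 2, Blokhuis, Storme and Szőnyi [3] and Blokhuis, Lovász, Storme and Szőnyi [2] proved structure theorems when |B| − tq is at most about q^{2/3}, or q^{2/3}√p if q is a sixth power. In that range all pieces but at most one are Baer subplanes. In the full range of small sets, the best results I know are the following congruences.

* A minimal t-fold blocking set of PG(2,q) with |B| < tq + (q+3)/2 meets every line in t mod p points [2].
* A minimal t-fold s-blocking set of PG(m,q) with |B| ≤ tq^s + (q^s−1)/2 meets every subspace of codimension s in t mod p points [9].

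**Results.** Points of multisets are counted with multiplicity. There is no restriction on h.

**Theorem 1.** *Let B be a multiset in PG(2,q) with |B| < (t+1)q that meets every line in t mod p points, where t ≥ 1. Suppose that p > 100t³, or that B is a set and p > 100t². Then*

B = B₁ + ⋯ + B_t + pD,

*where the B_i are linear blocking sets and D is a multiset. Each B_i is a line, or is F_Q-linear and has a (Q+1)-secant for some Q = Q_i < q.*

**Theorem 2.** *There is an absolute constant C with the following property. Let p > Ct⁴ and 1 ≤ s < m. Let B be a multiset in PG(m,q) with |B| < (t+1)q^s that meets every subspace of codimension s in t mod p points. Then B = B₁ + ⋯ + B_t + pD, where the B_i are linear s-blocking sets.*

**Corollary 3.**

1. *If p > 100t², every minimal t-fold blocking set of PG(2,q) with fewer than tq + (q+3)/2 points is a disjoint union of t linear blocking sets.*
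2. *If p > Ct⁴, every minimal t-fold s-blocking set of PG(m,q) with at most tq^s + (q^s−1)/2 points is a disjoint union of t linear s-blocking sets.*
3. *Let t ≥ 2, p > 100t² and h > 1, and let Q₀ be the order of the largest proper subfield of F_q. Every t-fold blocking set of PG(2,q) has at least t(q + q/Q₀ + 1) points.*

*Proof.* Parts 1 and 2 follow from the theorems and the congruences above, since minimality forces D = 0. For part 3, a smaller set would contain t disjoint linear blocking sets, none of which can be a line. An F_Q-linear blocking set with a (Q+1)-secant has at least q + q/Q + 1 points [8, Theorem 4.1]. ∎

The bound in part 3 is the conjectured one, and it matches the constructions for t = 3 in [7]. The cases in which p is small compared with t are not settled here.

**Method.** Borges and Conceição [5] construct Frobenius nonclassical curves from polynomials that are multilinear in x, x^Q, …, x^{q/Q}, on which Frobenius acts by a cyclic shift. We use this idea in reverse. The Rédei polynomial R of B satisfies the Frobenius nonclassicality equation x^q·∇R = 0. Each irreducible piece of B gives a cover of the plane, and we show that the data defining this cover are multilinear in the above sense. So the cover is trivial, and the cyclic shift then produces the space U.

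The use of R goes back to Rédei, Blokhuis and Szőnyi, and the Wronskians follow Stöhr and Voloch [11]. A one-variable relative of the descent in Section 6 appears in Borges and Reis [6].

## 2. Tools

Throughout, p > 100t², Q ≥ p is a power of p, and 𝕜 is the algebraic closure of F_q. Powers of vectors, matrices and other arrays are taken entrywise. The symbol ∝ denotes proportionality.

### Heights

Put K = 𝕜(x₁,x₂) and x = (1,x₁,x₂). Let L/K be an extension of degree at most t, and let φ: X → P² be the normalization of the plane in L. Since t < p, the cover is separable and tame. By purity, it is étale off its branch curve.

A prime divisor Γ of X has a valuation v_Γ, a ramification index n_Γ, and a degree deg Γ = deg(φ_*Γ)/[L:K]. For a nonzero array w over L, let v_Γ(w) be the least valuation of an entry. Put

ht w = −Σ v_Γ(w) deg Γ,  δ(L) = Σ (n_Γ−1) deg Γ.

The height is independent of scaling and of L. We have ht(w^Q) = Q ht w and ht(Aw) ≤ ht A + ht w. By Gauss's lemma, [L:K] ht w is the x-degree of the primitive polynomial proportional to the norm of Σ w_i z_i. In particular, if ht w < 1/t, then w is proportional to a constant array.

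Let D^α be the Hasse derivatives in x₁, x₂, and let ∂₁, ∂₂ be those of order one. We use four standard facts.

**(H1)** *If the ratios of the entries of w generate L, then δ(L) ≤ 2(t−1) ht w.*

Choose constant combinations w₁, w₂ of the entries with L = K(w₁/w₂). The discriminant of the cover divides that of the primitive binary form proportional to the norm of w₁z₁ + w₂z₂.

**(H2)** *We have v_Γ(D^α u) ≥ v_Γ(u) − |α|n_Γ. If v_Γ(u) ≥ 0, then also v_Γ(D^α u) ≥ −2|α|(n_Γ−1).*

The D^α preserve the local rings of P² and of its étale covers. Étale-locally, the ring at Γ is obtained by adjoining an n_Γ-th root of a uniformizer. The binomial series gives the first bound. The second follows, since n_Γ ≤ 2(n_Γ−1) when n_Γ > 1.

**(H3)** *Let ρ be a power of p and Ψ ∈ L[y₀,y₁,y₂] a nonzero form whose coefficients have height less than ρ/t. Then Ψ(x^ρ) ≠ 0.*

The norm of Ψ is proportional to a bihomogeneous polynomial of x-degree less than ρ. The substitution y = x^ρ keeps its monomials distinct.

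**(H4)** *Let u ≠ 0 satisfy v_Γ(u) ≥ m_Γ for all Γ, where −Σ m_Γ deg Γ ≤ d. Then the "zero divisor" Σ(v_Γ(u)−m_Γ)Γ pushes forward to a plane curve of degree at most td.*

This is the product formula. When we say that a homogeneous expression vanishes along Γ, each array in it is first scaled to have valuation 0 at Γ.

### Q-linear arrays

Call an array w *separable* if some ratio of its entries has nonzero differential. Call w *Q-linear* if w ∝ M^Q x for a matrix M over L with three columns, whose rows are indexed by the entries of w. Such a w is separable exactly when rank M ≥ 2.

The monomials x₁^i x₂^j with i, j < Q form a basis of L over L^Q. So identities of degree less than Q in x, with coefficients in L^Q, hold formally. By unique factorization, **a separable Q-linear array determines M up to a scalar.** We refer to this as uniqueness.

**Lemma 4.** *If rank M ≥ 2, then ht(M^Q x) ≥ (Q−2t) ht M + 1.*

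*Proof.* Fix Γ. Use an affine chart containing its generic point, and scale M so that v_Γ(M) = 0. Suppose that m_Γ = v_Γ(M^Q x) > 0. Two columns of M^Q are the partial derivatives of M^Q x, and the third is a combination of these and M^Q x. So (H2) gives m_Γ ≤ n_Γ ≤ t.

The curve Γ is separable over its image. Differentiating M^Q x = 0 along Γ therefore gives a second kernel vector. Hence a fixed nonzero 2×2 minor of M vanishes along Γ, and Σ m_Γ deg Γ ≤ 2t ht M. Finally, ht(M^Q x) = Q ht M + 1 − Σ m_Γ deg Γ. ∎

**Lemma 5.** *Let 𝒪 be a unique factorization domain containing x₁, x₂ and stable under the D^α. Let N be a matrix over 𝒪 whose entries are coprime and are killed by D^α for 0 < |α| < Q. If Nx = λw with λ and w over 𝒪, then λ^{Q−2} divides w∧∂_j w for j = 1, 2.*

*Proof.* The columns of N are N_j = w∂_jλ + λ∂_j w for j = 1, 2, and N₀ = λw − x₁N₁ − x₂N₂. Let π be a prime factor of λ. By coprimality, π ∤ ∂_jλ for some j. Hence π² ∤ λ and π ∤ ∂_jπ.

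Modulo π all columns are multiples of w, so π divides every 2×2 minor μ of N. If π^i exactly divides μ with 0 < i < Q, then

0 = D_j^{(i)}μ ≡ (∂_jπ)^i μ/π^i ≢ 0 (mod π),

which is impossible. Thus λ^Q divides all the minors, and hence divides Nx∧N_j = λ² w∧∂_j w. ∎

**Lemma 6.** *Let ρ ≥ Q be a power of p, and put H = 1.1ρ/Q. Let A be a matrix over L with three columns and rank at least 2. Suppose that ht A ≤ H, that δ(L) ≤ 2(t−1)H, and that Ax^ρ is separable.*

*If A is not Q-linear, there are constant combinations w₁, w₂ of the entries of Ax^ρ, and multi-indices α₀, …, α₅ of order at most 5Q/p, such that*

Δ = det( D^{α_i}(w₁, x₁w₁, x₂w₁, w₂, x₁w₂, x₂w₂) ) ≠ 0.

*Scaling A by λ multiplies Δ by λ⁶, and the zero divisor of Δ pushes forward to a curve of degree at most 7tρ.*

*In particular, if Ax^ρ is Q-linear, then so is A.*

*Proof.* Put w = Ay, where y consists of three indeterminates that are constant for the D^α. For a pair of constant combinations w₁, w₂ of its entries, let u be the displayed row of six functions.

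Suppose first that, for every pair, the six functions are dependent over L^Q(y). Then every ratio w₁/w₂ is a quotient of linear forms in x over L^Q(y). Fix w₂ ≠ 0. The ratios not in L^Q(y) have a common denominator, since otherwise the sum of two of them would have two poles.

So Nx = λw for a matrix N over L^Q[y] with coprime entries. The entries of w are coprime in L[y] because rank A ≥ 2, so λ ∈ L[y]. By Lemma 5, λ^{Q−2} divides the w∧∂_j w, which are quadratic in y and not both zero. Hence λ ∈ L. Comparing coefficients of y shows that A is Q-linear.

We may therefore fix a pair whose six functions are independent over L^Q(y). Let V_i be the L(y)-span of the rows D^α u with |α| ≤ iQ/p. If V_i = V_{i+1}, then V_i is stable under the D^α with |α| ≤ Q/p. Those with α ≠ 0 kill its reduced echelon basis, which is thus defined over L^Q(y). By independence, V_i is then the whole space. It follows that dim V_i ≥ i+1 for i ≤ 5.

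Choose six independent rows greedily by increasing order. Then |α_i| ≤ iQ/p. By Leibniz's rule and the greedy choice, their determinant Δ(y) scales by λ⁶. It is a sextic form in y, and (H2) gives

v_Γ(Δ(y)) ≥ 6v_Γ(A) − 30(Q/p)(n_Γ−1).

The resulting bound on its height is

6H + 60(t−1)(Q/p)H ≤ 66tρ/p < ρ/t.

The substitution y = x^ρ commutes with our derivatives. So Δ = Δ(x^ρ) is nonzero by (H3), and (H4) bounds the degree by (6t+1)ρ.

Finally, if Ax^ρ is Q-linear, the six functions are dependent over L^Q, which forces Δ = 0. ∎

## 3. Factoring the Rédei polynomial

We begin the proof of Theorem 1. In this section x = (x₀,x₁,x₂). Represent each point of B by a vector b ∈ F_q³, and let ℓ_b be the line b·x = 0 of the dual plane. For a rational point a of the dual plane, let m_a count the lines ℓ_b through a, with multiplicity.

Subtracting a multiset pD, we may assume that the largest multiplicity μ is less than p. Then μ ≤ t. Otherwise each line through a point of multiplicity μ would contain at least t+1 further points, which is too many. In both cases of the theorem, p > 100μt².

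Write |B| = t(q+1) + k, so that k < q. Double counting gives

Σ(m_a−t) = tq + k(q+1),  Σ(m_a−t)² ≤ k² + qμ|B|.

Each m_a−t is a nonnegative multiple of p. The first identity gives p | k and k > −t, so k ≥ 0. The second sum is at least p times the first, which gives (p−μ−1)k ≤ μtq. Hence

tk < q/98.  (1)

Let R = ∏_{b∈B}(b·x). The form Σ(b·x)^{q−1} vanishes on F_q³, so it is zero. Thus x^q·∇R = 0.

Consider (v·∇)^{t+1}R as a form in v. It is killed by x^q·∇_v, and also by x·∇_v, by Euler's identity. It is therefore a polynomial multiple of det(x,x^q,v)^{t+1}, and comparing x-degrees shows that it is zero.

So the coefficients of E(x;v) = (v·∇)^t R/t! are p-th powers. Moreover, E(x;x) = R and E(x;v+λx^q) = E(x;v).

Let 𝒦 be the kernel of x^q: 𝒪³ → 𝒪(q) on P². Then E is a section of (Sym^t𝒦)(tq+k). By the Koszul complex, this sheaf is the quotient of Sym^t(𝒪³)(k) by a sum of copies of 𝒪(k−q). The latter has no H⁰ or H¹. Hence there is a unique form F(x;z) of bidegree (k,t) with E(x;v) = F(x;v×x^q). Differentiating and using uniqueness shows that the coefficients of F are p-th powers. We have

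R = F(x; x×x^q).  (2)

Factor F in 𝕜[x,z]. Its content in 𝕜[x] is a p-th power and contributes to pD. Every other irreducible factor has multiplicity less than p, so its x-derivatives vanish too. Through (2), each such factor defines a submultiset of B, and its bidegree still satisfies (1). Theorem 1 therefore follows from the next statement.

**Proposition 7.** *Let F be irreducible of bidegree (k,t), with t ≥ 1, p > 100t² and tk < q/98. Suppose that its coefficients are p-th powers and that (2) holds for a multiset B. Then t = 1, and B is congruent modulo p to a linear blocking set as in Theorem 1.*

We prove this in the rest of this section and in Sections 4–7. By (2), m_a ≥ t for all a, so there are at least q+1 distinct lines ℓ_b. Also,

Σ_{a∈ℓ_b}(m_a−t) ≥ q for every b ∈ B.  (3)

If k = 0, choose a with m_a > t. The term of order t of R at a is F(v×a), so F vanishes on the line a·z = 0. Thus F ∝ a·z and B is a line.

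Now let k > 0. Let Q be the largest power of p such that the coefficients of F are Q-th powers. Write

F(x;β^Q) = G(x;β)^Q,  r = q/Q,  e = k/Q.

Then G is irreducible of bidegree (e,t), and te < r/98.

**Lemma 8.** *Over the algebraic closure of K, G is a product of linear forms in β.*

*Proof.* Let t ≥ 2, and let 𝓗 be the Hessian determinant of G with respect to β. It has x-degree 3e.

The coefficients of F(x;v×x^q) are t-th derivatives of R, up to constants. They vanish to order at least m_a−t at a rational point a. So a^{1/Q}·β divides G modulo the ν_a-th power of the maximal ideal of a, for some ν_a ≥ min(m_a−t,q)/Q.

The Hessian of a form vanishes on any linear factor of that form. Hence 𝓗(x;b^{1/Q}) vanishes to order at least ν_a at each rational a ∈ ℓ_b. By (3), these orders sum to at least r > 3e. So for every x ∈ ℓ_b, the point β = b^{1/Q} is a common zero of 𝓗, G and x^r·β.

Suppose G ∤ 𝓗. Then Res_β(G,𝓗,y·β) is nonzero, of x-degree at most 6te < r and y-degree 3t(t−2). At y = x^r it is a nonzero form of degree less than 3t²r < q. But it vanishes on all the ℓ_b, a contradiction.

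So G | 𝓗. Since t < p, the curve G = 0 over K is geometrically reduced, and each nonlinear component has only finitely many flexes. Thus all its components are lines. ∎

## 4. The covering surface

Return to x = (1,x₁,x₂). By Lemma 8, G is proportional to the norm of g·β, where the ratios of g ∈ L³ generate an extension L/K of degree t. The vector g is separable, by the maximality of Q. Its height is γ = e/t, and δ = δ(L) ≤ 2(t−1)γ.

Define the matrix P₀ by P₀y = y×g, and put

f = g^Q,  ω = P₀^Q x = x×f,  η = P₀x^r,  R₁ = x·η^Q = det(x,x^q,f).

By (2) and Gauss's lemma, the zero divisor of R₁ on X pushes forward to R = 0. Call its components *lifted lines*. Along a lifted line over ℓ_b we have x×x^q ∝ b, so b·f = 0 and b^{1/Q}·g = 0.

**Lemma 9.** *We have γ ≤ 1.1r/Q and r ≥ Q, and J = det(g,∂₁g,∂₂g) is nonzero.*

*Proof.* The array (g×∂₁g, g×∂₂g) is nonzero and has height at most 2γ + 2δ ≤ 4tγ < r/t. Put ξ_j = det(x^r,g,∂_j g). Then ξ = (ξ₁,ξ₂) is nonzero by (H3), and ht ξ ≤ r + 4tγ.

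The vector field θ = Σ(f_j−f₀x_j)∂_j is tangent to every unramified lifted line not at infinity. Along such a line, x^r, g and θg are all orthogonal to b^{1/Q}. So det(x^r,g,θg) vanishes along at least q − 2te > q/2 divisors. If it were nonzero, (H4) would allow only tr + 4te + k + t < q/2. It is therefore zero, which means that ξ ∝ (ω₁,ω₂).

Since ω·x = 0, we get ht ω ≤ ht ξ + 1. Lemma 4 now gives

(Q−2t)γ ≤ ht ξ ≤ r + 4tγ.

Hence γ ≤ 1.1r/Q. As γ ≥ 1/t, we get r > Q/p, so r ≥ Q.

If J = 0, the two vectors g×∂_j g are dependent. Then ht ξ ≤ 4tγ, contradicting the left inequality. ∎

Let 𝒞 ⊂ P² be the union of the line at infinity, the branch curve, and the image of the zero divisor of J. Then

deg 𝒞 ≤ 1 + tδ + t(3γ+4δ) ≤ 10te < r/9.

Off φ⁻¹(𝒞), both φ and the map to P² defined by g are étale. Call a lifted line *good* if it does not lie over 𝒞. Good lines lie over at least q+1−r/9 > q/2 of the ℓ_b. Call a point a ∉ φ⁻¹(𝒞) *simple* if η(a) = 0.

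**Lemma 10.** *Near a simple point, the zero divisor of R₁ is reduced and consists of Q+1 smooth branches, all on good lines. The simple points of any good line lie over more than 3r/4 points of the plane.*

*Proof.* At a simple point a, the functions η₁, η₂ are local coordinates, because g is étale and d(x^r) = 0. Since x^r·η = 0,

R₁ = (x₁−x₁^q)η₁^Q + (x₂−x₂^q)η₂^Q.

As ∂_jR₁ = η_j^Q, its divisor is reduced near a. Its multiplicity is at least Q and its branches map to rational lines, so φ(a) is rational. The formula then gives multiplicity exactly Q+1.

Let Λ be the normalization of a good line, of degree m over ℓ_b and of genus g_Λ. The cover Λ → ℓ_b is tame and branched only over 𝒞, so 2g_Λ−2 ≤ m deg 𝒞.

Both x^r and g map Λ to the line orthogonal to b^{1/Q}. The first map has degree mr. The second is separable of some degree e′. We have e′ ≤ e, because the norm of g·β from Λ divides the restriction of G to ℓ_b.

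The two maps have mr+e′ coincidences, counted with multiplicity. A coincidence of multiplicity i is a zero of dg of order at least i−1, and dg has 2e′+2g_Λ−2 zeros. So there are at least mr − e − m deg 𝒞 distinct coincidences, of which at most m deg 𝒞 lie over 𝒞. The others are simple points, and they lie over at least r − e − 2 deg 𝒞 > 3r/4 points. ∎

## 5. A periodic sequence of matrices

**Proposition 11.** *The matrix P₀ extends to a sequence P₀, P₁, … of 3×3 matrices over L, periodic up to scalars, such that:*

1. *P_i g = 0 and ht P_i ≤ 1.1r/Q;*
2. *at each simple point a, P_i can be scaled to be regular with P_i(a) of rank 2;*
3. *along each good line over ℓ_b, P_i^Q x is a multiple of b^{1/Q^i};*
4. *P_{i+1}^Q x ∝ P_i x^r.*

*Proof.* The matrix P₀ satisfies 1–3. Suppose that P_i does, and put w = P_i x^r.

Differentiating property 3 along a good line shows that P_i^Q maps the whole plane b^⊥ into the multiples of b^{1/Q^i}. This plane contains x^q. So along the line, w is a multiple of the constant vector b^{1/Q^{i+1}}.

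At a simple point a, write w = P_i(x^r − g/g₀). The vector in parentheses has first entry 0, and its other two entries are local coordinates. The kernel of P_i(a) is spanned by g(a). Thus w(a) = 0 and dw(a) has rank 2. In particular, w is separable.

We claim that P_i is Q-linear. Otherwise take w₁, w₂ and Δ from Lemma 6, with ρ = r. Let l₁, l₂ be the linear parts of w₁, w₂ at a simple point a. They are constant combinations of 1, x₁, x₂.

The direction of w is constant along each of the Q+1 branches through a, so l₁w₂ − l₂w₁ vanishes on all of them. If l₁ = 0, then w₁ itself vanishes on all of them. In either case, a nontrivial constant combination of the six functions in Δ has order at least Q+1 at a. Hence Δ has order at least Q+1−5Q/p > Q/2 at a.

So Lemma 6 gives a plane curve of degree at most 7tr with multiplicity greater than Q/2 at the image of every simple point. Since (3r/4)(Q/2) > 7tr, it contains the image of every good line, by Lemma 10. There are more than q/2 > 7tr such lines. This contradiction proves the claim.

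Since Q | r, the vector w is Q-linear too. Define P = P_{i+1} by w ∝ P^Q x. Lemma 4 gives (Q−2t) ht P ≤ r + 1.1r/Q, so ht P ≤ 1.1r/Q.

At a simple point a, scale P to have coprime entries in the regular local ring 𝒪_a. Then P^Q x = λw with λ ∈ 𝒪_a. The vectors w×∂₁w and w×∂₂w have an isolated common zero at a, so λ is a unit by Lemma 5. Hence P(a) has rank at least 2. Property 3 also follows, since every good line contains a simple point.

Both x and f lie in b^⊥ along a good line, so P^Q x × P^Q f vanishes there. Since t(3.3r+1) < q/2, it vanishes identically by (H4). If Pg ≠ 0, then w ∝ (Pg)^Q would be inseparable. So Pg = 0, which completes properties 1 and 2.

Finally, choose j ≥ 1 such that Q^j is a power of q. Then P_j^Q x × ω vanishes along all good lines, hence identically by (H4). Uniqueness gives P_j ∝ P₀. By property 4 and uniqueness, the sequence is periodic. ∎

## 6. Descent to a multilinear form

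We construct arrays T_{i,j} over L, viewed as vector-valued multilinear forms in j vector arguments. Start with T_{i,0} = P_i^Q x and T_{i,1} = P_i. The induction hypothesis at level j ≥ 1, with ρ = q/Q^j ≥ 1, is that the T_{i,j} are periodic in i up to scalars and that, for all i:

* (a) T_{i,j−1} ∝ T_{i,j}^Q(·,…,·,x);
* (b) T_{i+1,j−1} ∝ T_{i,j}(x^ρ,·,…,·);
* (c) T_{i,j−1} is separable.

Proposition 11 gives this for j = 1. Assume it at all levels up to j. Iterating (a) gives

T_{i,0} ∝ T_{i,j}^{Q^j}(x, x^Q, …, x^{Q^{j−1}}).  (4)

By Lemma 4 and (a)–(c), we have (Q−2t) ht T_{i+1,j} ≤ ht T_{i,j} + ρ. Taking the maximum over a period gives

ht T_{i,j} ≤ ρ/(Q−2t−1) ≤ 1.1ρ/Q.  (5)

Thus periodicity keeps the constant in (5) independent of j.

Suppose ρ > 1. Then T_{i,j} is separable by (b) and (c), so its height is at least 1/t. By (5), ρ > Q/p, and hence ρ ≥ Q.

View T_{i,j} as a matrix A whose three columns correspond to its first argument. Its rank is at least 2, since otherwise (4) would make T_{i,0} inseparable. The array Ax^ρ ∝ T_{i+1,j−1} is separable and Q-linear. Apply Lemma 6 over the field generated over K by the ratios of the entries of A. By (H1) and (5), this field satisfies the ramification hypothesis. We conclude that T_{i,j} is Q-linear.

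This defines T_{i,j+1} satisfying (a), uniquely up to scalars and hence periodically. Substituting into (b) gives

T_{i+1,j−1} ∝ [T_{i,j+1}(x^{ρ/Q},·,…,·)]^Q(·,…,·,x).

By uniqueness, the bracket is proportional to T_{i+1,j}. This is (b) at level j+1.

The induction continues until ρ = 1. So q = Q^n, where n ≥ 2 by Lemma 9. By (5), ht T_{0,n} < 1/t, so T_{0,n} is proportional to a constant array. Then (4) gives

ω ∝ W₀ := T(x, x^Q, …, x^{Q^{n−1}}),  (6)

with T multilinear over 𝕜. By uniqueness, P₀ is proportional to a matrix over K. The ratios of g therefore lie in K, and **t = 1**.

## 7. Recovering the vector space

Now X = P². We use homogeneous coordinates and take g and the P_i to consist of coprime forms.

Write W₀ = M₀^Q x, where M₀ = T^{1/Q}(·,x,…,x^{Q^{n−2}}). Then W₁ = M₀x^r again has the shape (6): its tensor is a cyclic shift of T^{1/Q}. Continuing, we obtain W_i = M_i^Q x and W_{i+1} = M_i x^r for all i.

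By induction and uniqueness, M_i = C_iP_i for nonzero forms C_i. In particular e ≤ (r−1)/(Q−1). With d = (q−1)/(Q−1), this gives |B| ≤ q+d.

We also have C_{i+1}^Q P_{i+1}^Q x = C_iP_i x^r. At a simple point a, both P_{i+1}^Q x and P_i x^r vanish to order exactly one. So ord_a C_i = Q ord_a C_{i+1} for all i, which forces C₀(a) ≠ 0. Thus W₀ and W₁ vanish at a, and their differentials there have rank 2.

**Lemma 12.** *On a good line ℓ_b, write W₀ = Φ₀b and W₁ = Φ₁b^{1/Q}. Then Φ₁/Φ₀ is a nonzero constant.*

*Proof.* Both forms are nonzero, because ℓ_b contains a simple point. In F_q-rational coordinates on b^⊥, write Φ_i = τ_i(x,x^Q,…,x^{Q^{n−1}}) with τ_i multilinear. Then

τ₁(y₀,…,y_{n−1}) = τ₀^{1/Q}(y_{n−1},y₀,…,y_{n−2}).

Since M_i^Q f = 0, both gradients τ_i(·,x^Q,…,x^{Q^{n−1}}) annihilate f, so their determinant is zero. Before the substitution y_j = x^{Q^j}, this determinant has degree 2 < Q in each y_j. It therefore vanishes identically, and τ₁/τ₀ does not involve y₀.

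The irreducible factors of a multilinear form involve disjoint blocks of its arguments, which we index by Z/n. We have shown that τ₀ and τ₁ share the factor involving y₀. Let I be its block. By the shift formula, I+1 is also a block of τ₀.

If 1 ∉ I, the ratios of f on ℓ_b would be Q²-th powers, although g is separable on ℓ_b. So 1 ∈ I ∩ (I+1). Hence I = I+1 = Z/n, and τ₁ ∝ τ₀. ∎

By Lemma 12, for each good ℓ_b there are exactly Q−1 vectors u ∈ 𝕜*b such that, for some form Φ,

W₀ = Φu and W₁ = Φu^{1/Q} on ℓ_b.

They form an F_Q*-orbit. Let A consist of all these vectors together with 0. Then |A| ≤ 1 + (Q−1)(q+d) = Qq.

Let a be a simple point of ℓ_b. Choose a tangent vector v to ℓ_b at a with dΦ(v) = 1. Then

u = dW₀(v) = dW₁(v)^Q.

The solutions v of dW₀(v) = dW₁(v)^Q in the tangent plane at a form an F_Q-space. A relation Σc_iv_i = 0 among solutions implies Σc_i^Q v_i = 0. So F_Q-independent solutions are 𝕜-independent, and there are at most Q² solutions. The Q+1 lines through a supply Q²−1 nonzero ones. Therefore **the vectors of A belonging to the lines through a, together with 0, form a two-dimensional F_Q-space.**

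Each nonzero u ∈ A lies in more than 3r/4 such spaces, which meet pairwise in F_Q u. Their union has more than (3r/4)(Q²−Q) > 2Qq/3 elements and lies in A ∩ (A+u).

The function z ↦ |A∖(A+z)| is subadditive, and on A it is less than |A|/3. So every sum of three elements of A lies in A−A = A+A. Hence U = A+A is an F_Q-space. Each of its elements has more than |A|/3 representations as a difference of elements of A. Thus 2Qq/3 < |U| < 3Qq, and so |U| = Qq.

If u, u′ and u+u′ are multiples of three pairwise independent rational vectors, then u and u′ lie in the same set λF_q³. So the union above, which contains more than half of U, lies in one such set. Hence so does U, and after scaling, U ⊂ F_q³.

Both B and 𝓑(U) have size at most q+d. Both contain, with multiplicity one, the at least q+1−r/9 points corresponding to good lines. So their difference modulo p has support smaller than q, and it sums to zero on every line. A nonzero function with zero line sums has support at least q+2, as the lines through one point of the support show. Thus B ≡ 𝓑(U) mod p. Any simple point gives a (Q+1)-secant.

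This proves Proposition 7 and Theorem 1. ∎

## 8. Proof of Theorem 2

We pass to a plane over an extension field, as Szőnyi and Weiner [10] do. We also use the linearity test of Blum, Luby and Rubinfeld [4] (see also [1]): a map between finite abelian groups that is additive on all but a small fraction ε of pairs agrees with a homomorphism outside a fraction O(ε) of its domain.

Put V = F_q^{m+1}, q′ = q^s and ε = t³/p. All implied constants are absolute.

Choose a random F_q-linear map π: V → F_{q′}³. Independent vectors have independent uniform images. By Markov's inequality, we can fix π so that, among points of B:

* none lies in the kernel;
* O(t²) pairs have F_{q′}-dependent images;
* O(t³q′²) noncollinear triples have F_{q′}-dependent images.

Each line of PG(2,q′) pulls back to a subspace of codimension at most s. By double counting, such a subspace meets B in t mod p points. So Theorem 1 gives

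π_*B ≡ 𝓑(U₁) + ⋯ + 𝓑(U_t) (mod p).

Choose a map σ sending each point of π(B) to a preimage in B.

Fix U = U_i, an F_Q-space of size Qq′. Extend π linearly to V⊗F_{q′}. For nonzero u ∈ U, let ψ(u) be the unique vector of V⊗F_{q′} that spans the point σ⟨u⟩ and satisfies πψ(u) = u. Put ψ(0) = 0.

Call u *light* if U ∩ F_{q′}u = F_Q u. The set 𝓑(U) has at least q′+1 points, and a point whose vectors are not light accounts for at least Q²−1 vectors. So all but a fraction O(1/Q) of U is light.

For independent light vectors u, u′, the points ⟨u⟩, ⟨u′⟩, ⟨u+u′⟩ determine the pair (u,u′) up to F_Q*. Hence, for all but a fraction O(ε) of pairs, these three points are distinct and their images under σ are collinear. For such a pair, π is injective on the corresponding two-dimensional subspace of V⊗F_{q′}. So ψ(u+u′) = ψ(u)+ψ(u′), and ψ(u), ψ(u′) lie in the same set λV.

By the linearity test and averaging, there are an additive map ψ₀ and a scalar λ such that ψ(u) = ψ₀(u) ∈ λV outside a fraction O(ε) of U. Each of the conditions

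ψ₀(u) ∈ λV,  πψ₀(u) = u,  ψ₀(cu) = cψ₀(u) (for fixed c ∈ F_Q)

defines a subgroup containing more than half of U, so each holds on all of U. Thus U′ = λ⁻¹ψ₀(U) ⊂ V has Qq′ elements and is stable under F_Q, which forces F_Q ⊆ F_q. So 𝓑(U′) is a linear s-blocking set.

Counting light vectors shows that 𝓑(U′) and σ𝓑(U) differ in O(εq′) points. Also, B and σ_*π_*B differ at O(t²) points. Therefore the function B − Σ𝓑(U_i′) mod p has support of size O(tεq′ + t²). This is less than q^s when C is large enough.

This function sums to zero on every subspace of codimension s. A random such subspace through one point of the support contains any given other point with probability less than q^{−s}. If the support were nonempty, some such subspace would meet it in exactly one point, which is impossible. So B ≡ Σ𝓑(U_i′) mod p. Since t < p, the difference is pD for a multiset D. ∎
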